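# Regularity of crack fronts for Mumford–Shah minimizers in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the singular set of a Mumford–Shah minimizer in $\mathbb R^n$, $n\ge3$, is close to a half-hyperplane in one ball, then in a smaller ball it is a $C^{1,\alpha}$ hypersurface with boundary. No topological assumption is made. Without a fidelity term, the boundary (the crack front) is $C^\infty$. We deduce uniqueness of the blow-up and the sharp integrability $\nabla u\in L^{4,\infty}$ at the front, a Bernstein theorem, and a structure theorem in $\mathbb R^3$.

## 1. Introduction

A *pair* $(u,K)$ in an open set $\Omega\subset\mathbb R^n$ consists of a relatively closed rectifiable set $K$ and a function $u\in W^{1,2}_{\rm loc}(\Omega\setminus K)$ with locally finite energy measure
$$\mu=|\nabla u|^2dx+\mathcal H^{n-1}|_K .$$
It is *reduced* if $K$ is the support of $\mathcal H^{n-1}|_K$. A *$\Lambda$-minimizer* is a reduced pair that minimizes $\mu(B)+\int_BG(x,u)\,dx$ under compactly supported changes in every $B\Subset\Omega$. Here $G$ is some function with $|G|\le\Lambda$ that is $\Lambda$-Lipschitz in $u$.

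The case $\Lambda=0$ is the homogeneous Mumford–Shah functional. By truncation, the definition also covers bounded minimizers with the usual fidelity term $\beta\int(u-u_0)^2$, $u_0\in L^\infty$. For $s\le1$, the rescaled pair $(s^{-1/2}u(s\,\cdot),K/s)$ is an $s\Lambda$-minimizer.

Write $x=(y,z)\in\mathbb R^2\times\mathbb R^{n-2}$ and $y=re^{i\theta}$. The *model crack front* is
$$P=\{y_2=0,\ y_1\ge0\},\qquad U=b\sqrt r\cos\tfrac\theta2\quad(0<\theta<2\pi),\qquad b=\sqrt{2/\pi}.$$
For $n=2$ this is the crack tip.

### Previous results

The planar theory is now complete.

- Bonnet and David [BD] proved that the crack tip is minimizing and rigid; see also [DDF].
- Alberti, Bouchitté and Dal Maso [ABD] left open whether it has a calibration. Carioni and Patrini [CP] showed that it does not.
- Regularity up to the tip is due to Andersson and Mikayelyan [AM] and to De Lellis, Focardi and Ghinassi [DFG]; see also [DF].
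- Deangelis [Dea] recently proved the Mumford–Shah conjecture.

For $n\ge3$, the known regularity theorems concern models with no Dirichlet energy: hyperplanes (Ambrosio, Fusco and Pallara [AFP]) and the minimal cones $Y$ and $T$ in $\mathbb R^3$ (Lemenant [L1]). De Philippis and Figalli [DPF] proved that $\nabla u\in L^p_{\rm loc}$ for some $p>2$. De Giorgi conjectured this for all $p<4$.

The model $(U,P)$ is known to be minimizing [D]. Lemenant [L2] proved a rigidity theorem for global minimizers in $\mathbb R^3$ whose singular set is *contained* in a half-plane. Lemenant and Mikayelyan [LM] studied stationary solutions with $K=P$. To my knowledge, no regularity theorem at a crack front was known in any dimension $n\ge3$.

### Results

**Theorem 1.** *Let $n\ge3$ and $0<\alpha<\frac12$. There are $\varepsilon_0,\rho,C>0$, depending only on $n$ and $\alpha$, with the following property. Let $(u,K)$ be a $\Lambda$-minimizer in $B_1$ with*
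$$\Lambda+\operatorname{dist}_{\rm Hausdorff}(K\cap B_1,P\cap B_1)\le\varepsilon_0 .$$
*Then the following hold in $B_\rho$.*

1. *$K$ is a $C^{1,\alpha}$ hypersurface with boundary. More precisely, $K=\{y_1\ge h_1(z),\ y_2=\psi(y_1,z)\}$, with boundary $\Gamma=\{y=h(z)\}$, where $h$ and $\psi$ have $C^{1,\alpha}$ norm at most $C$.*
2. *At each point of $\Gamma$ the blow-up is unique, up to an additive constant, and is congruent to $(U,P)$. With $d=\operatorname{dist}(\cdot,\Gamma)$,*
$$\big|\,2\pi d\,|\nabla u|^2-1\big|\le Cd^\alpha .$$
*In particular $\nabla u\in L^{4,\infty}\setminus L^4$.*
3. *If $\Lambda=0$, then $\Gamma$ is $C^\infty$.*

**Theorem 2.** *Let $(u,K)$ be a $0$-minimizer in $\mathbb R^n$. If $K/R_j\to P$ locally in Hausdorff distance for some sequence $R_j\to\infty$, then $(u,K)$ equals $(U,P)$ up to an isometry and an additive constant.*

For $n=3$, call $x\in K$ *ordinary* if near $x$ the set $K$ is a $C^1$-diffeomorphic image of a plane, a half-plane, or the cone $Y$ (three half-planes meeting at $120^\circ$). Let $\nu$ denote the unit normal to $K$.

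**Theorem 3.** *Let $(u,K)$ be a $\Lambda$-minimizer in $\Omega\subset\mathbb R^3$.*

1. *There is a universal $\varepsilon>0$ such that $x\in K$ is ordinary whenever, for one ball $B=B_s(x)\subset\Omega$ with $s\le1$ and one unit vector $e$,*
$$s^{-2}\int_B|\partial_eu|^2+s^{-2}\int_{K\cap B}|\nu\cdot e|^2+\Lambda s\le\varepsilon .$$
2. *Among the points $x\in K$ at which $(K-x)/s$ has a limit as $s\to0$, all but countably many are ordinary.*

Only Theorem 3(1) uses [Dea]. We do not classify all blow-ups for $n\ge3$, and De Giorgi's conjecture remains open at other singular points.

### Method

The scheme is modelled on Simon's work on cylindrical tangent cones [S]. That work relies on a monotonicity formula, which is not available here. Two estimates replace it.

The first is a Caccioppoli inequality (§3). It combines a Pohozaev identity with the minimality of the planar crack tip on each slice, so it needs no competitor along the unknown front.

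The second is a non-concentration estimate (§5). It shows that, as one approaches the axis, the distance to the model grows hardly faster than it would under a translation.

The linearized problem (§4) has eight low-order modes. Four come from symmetries, and conservation laws remove the other four. The planar linearization was studied in [AM, DFG].

## 2. Preliminaries

### Known facts

A *global minimizer*, in Bonnet's sense, is a reduced pair in $\mathbb R^n$ whose energy cannot be lowered by any modification inside a ball that preserves the separation by $K$ of points outside the ball. We use the following results.

**(K1)** For balls in $\Omega$, $\mu(B_s)\le Cs^{n-1}(1+\Lambda s)$.

**(K2) Compactness** [D, §§37–38]. Let $(u_j,K_j)$ be $\Lambda_j$-minimizers in domains exhausting $\mathbb R^n$, with $\Lambda_j\to0$. A subsequence converges to a global minimizer $(u,K)$: $K_j\to K$ locally in Hausdorff distance, $\nabla u_j\to\nabla u$ in $L^2_{\rm loc}$, and $\mu_j\rightharpoonup\mu$.

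**(K3) Flat regularity** [AFP, Ch. 7–8]. Suppose in (K2) that near some point $K$ is a $C^1$ hypersurface and $\nabla u$ is bounded. Then near that point the $K_j$ are graphs converging in $C^1$, and the $\nabla u_j$ are uniformly Hölder continuous on each side.

**(K4) The plane** [B, BD].

(a) The crack tip is a $0$-minimizer in $\mathbb R^2$.

(b) Let $(u,K)$ be a planar global minimizer such that all components of $K$ but one lie in a common bounded set. Then $K$ is empty, a line, three half-lines meeting at $120^\circ$, or a half-line. In the last case $(u,K)$ is the crack tip up to an isometry and an additive constant.

Define the stress tensor
$$\mathsf S=(|\nabla u|^2I-2\nabla u\otimes\nabla u)\,dx+(I-\nu\otimes\nu)\,\mathcal H^{n-1}|_K.$$
Inner and outer variations give
$$\Big|\int\mathsf S:DX\Big|\le C\Lambda\Big(\int|X||\nabla u|+\int_K|X|\Big),\qquad\Big|\int\nabla u\cdot\nabla\varphi\Big|\le\Lambda\int|\varphi| .\tag{2.1}$$
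Here $X\in C_c^1$, and $\varphi\in W^{1,2}(\Omega\setminus K)$ is bounded with compact support in $\Omega$. For the first inequality, note that along a flow line of $X$ the change in $u$ alters $G$ by at most $\Lambda\int|\nabla u|$, plus $2\Lambda$ for each crossing of $K$.

Dependence on $z$ is measured by the *tilt measure*
$$\mathfrak t=|\nabla_zu|^2dx+|\nu_z|^2\,\mathcal H^{n-1}|_K .$$

**Lemma 2.1.** *In (K2), suppose that either (i) $\mathfrak t_j\to0$ on bounded sets, or (ii) $K$ is a cone invariant under translations in $z$. Then $(u,K)$ is independent of $z$, and its section is a planar global minimizer.*

*Proof.* In case (i), $\nabla_zu=0$. Apply (2.1) to $X=\varphi e$, where $e$ is a $z$-direction. By Cauchy–Schwarz, $\int\partial_e\varphi\,d\mu_j\to0$. Thus $\mu$ is invariant in $z$. So is the support $K$ of its singular part.

In case (ii), $K$ is a finite union of half-hyperplanes. The function $v=u(\cdot+e)-u$ is harmonic with Neumann conditions on the cone $K$, so the spherical means of $v^2$ are nondecreasing. By (K1), $\int_{B_R}v^2\le CR^{n-1}$ for large $R$. Hence $v=0$.

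Finally, suppose that an admissible planar competitor in a disc $D$ saves energy $\delta>0$. Use it in $D\times\{|z|<R\}$, and add the wall $\overline D\times\{|z|=R\}$ to the singular set. This preserves the separation condition and saves $c\delta R^{n-2}-CR^{n-3}$. That is positive for large $R$, a contradiction. ∎

### Distance to the model

Let $Q_s=\{r<s,\ |z|<s\}$. A point $q=(r,z)$ with $r>0$ labels a circle in $\mathbb R^n$, and we also regard $Q_s$ as a set of circles. Put $\mathsf D=(r\partial_r,\partial_\theta,r\nabla_z)$.

A pair is *graphical* over an open set of circles if two conditions hold:

- $K$ meets each circle exactly at $\theta=g(r,z)$, where $g\in C^1$ and $|g|<1$;
- the function $w(r,\theta,z)=u(r,\theta+g,z)-U(r,\theta)$ is $C^1$ for $0\le\theta\le2\pi$.

If the pair is graphical near $q$, set
$$N(q)=\min\Big\{1,\ |g|+|\mathsf Dg|+r^{-1/2}\max_\theta(|w|+|\mathsf Dw|)\Big\}.$$
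Otherwise set $N(q)=1$. Fix $\kappa=1/n$. For a pair in $Q_2$, define
$$a(q)=\sup_{|q'-q|<r/2}N(q'),\qquad\mathbf H(s)=s^{-n-\kappa}\int_{Q_s}a^2r^{1+\kappa}\,dr\,dz,\qquad\mathbf H=\mathbf H(1).$$
These quantities are scale invariant.

If $|q'-q|<r/4$, then $N(q)\le a(q')$. Average this over $q'$ and use Fubini and (K1). For $\Lambda\le1$ we get
$$N^2r^{n+\kappa}\le C\mathbf H\ \text{ on }Q_{3/4},\qquad\int_{Q_{3/4}}N^2r^{1+\kappa}\Big(d\mu+\frac{dx}r\Big)\le C\mathbf H .\tag{2.2}$$

A *frame* consists of an origin, an orthonormal basis, and a constant to be subtracted from $u$. Where $N$ is small, it is comparable to the same expression with $u-U$ in place of $w$, with $U$ continued analytically in $\theta$. Hence, on compact subsets of a region where $N\le\delta\ll1$, a change of frame of size $\delta$ leaves $N\le C\delta$.

**Lemma 2.2.** *There is $\delta_0>0$ such that the following holds. If $A'\Subset A\Subset\{r>0\}$ are open sets of circles, $N\le\delta_0$ on $A$, and $\Lambda\le1$, then*
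$$\|(w,g)\|_{C^{1,1/2}(A')}\le C_{A,A'}\big(\|(w,g)\|_{L^2(A)}+\Lambda\big).$$
*If $\Lambda=0$, the same holds for every $C^k$ norm.*

*Proof.* Write $K$ as $y_2=f(y_1,z)$, and let $u^\pm$ be the traces from above and below. From (2.1),
$$|\Delta u|\le\Lambda,\qquad\partial_\nu u^\pm=0,\qquad-\operatorname{div}\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}=|\nabla u^+|^2-|\nabla u^-|^2+O(\Lambda).\tag{2.3}$$
The last right-hand side is $O(N+\Lambda)$. Interior $W^{2,p}$ estimates therefore bound $g$ in $C^{1,1/2}$ by $C(\sup N+\Lambda)$.

The Neumann datum $-\partial_\nu U$ of $u-U$ then has the same bound in $C^{0,1/2}$. Schauder estimates give this bound for $w$ in $C^{1,1/2}$. Interpolation and the usual absorption on nested sets replace $\sup N$ by the $L^2$ norm. When $\Lambda=0$, these two steps can be iterated. ∎

Suppose that the limit set in (K2) is $P$. By Lemma 2.1 and (K4), the limit function is $\pm U$ plus a constant. After adjusting signs and constants, (K3) and dominated convergence give
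$$N_j\to0\text{ locally uniformly in }\{r>0\},\qquad\mathbf H_j\to0 .\tag{2.4}$$

## 3. A Caccioppoli inequality

**Proposition 3.1.** *Every $\Lambda$-minimizer in $Q_2$ with $\Lambda\le1$ satisfies $\mathfrak t(Q_{1/2})\le C(\mathbf H+\Lambda)$.*

Fix a smooth cutoff $\chi(r)\in[0,1]$, equal to $1$ for $r\le\frac12$ and supported in $r<\frac34$. For a planar pair, set
$$\mathcal P(u,K)=\int(\chi+r\chi')\,d\mu-\int\chi'(2ru_r-u)u_r\,dy-\int_Kr\chi'\nu_r^2\,d\mathcal H^1 .$$

**Lemma 3.2.** *Any planar pair, minimizing or not, with $N\le\delta<1$ on $\frac14\le r<\frac34$ satisfies $\mathcal P\ge-C\delta^2$.*

*Proof.* Suppose first that the pair equals the crack tip for $r\le\frac14$. Direct computation gives
$$\mathcal P=\int\mathsf S:D(\chi y)+\int\nabla u\cdot\nabla(\chi u).$$
If $(w,g)$ is smooth, integrate by parts. The result is a sum of integrals of products of two factors. One factor is an Euler–Lagrange expression from (2.3) with $\Lambda=0$. The other is $\chi(2ru_r-u)$ or $\chi\,y\cdot\nu$. Both vanish for the crack tip.

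Thus the constant and linear terms of $\mathcal P$ in $(w,g)$ vanish. The integrand of $\mathcal P$ is a smooth function of $(w,g)$ and its first derivatives. Hence $|\mathcal P|\le C\delta^2$, and this also holds for $C^1$ data.

In general, take a cutoff $\eta(r)$ that passes from $1$ to $0$ inside $(\frac14,\frac12)$. Define two pairs:

- $u'$ is the crack tip for $r\le\frac14$, and has coordinates $(1-\eta)(w,g)$ outside;
- $u''$ is the given pair for $r\le\frac14$, and has coordinates $\eta(w,g)$ outside.

Let $E$ be the energy in the disc $r<\frac12$. On the annulus the linear terms cancel, so
$$E(u)+E(U)=E(u')+E(u'')+O(\delta^2).$$
By (K4a), $E(u'')\ge E(U)$. Therefore $\mathcal P(u)-\mathcal P(u')=E(u)-E(u')\ge-C\delta^2$. The first case applies to $u'$, and the lemma follows. ∎

*Proof of Proposition 3.1.* By (K1) we may assume that $\mathbf H$ is small, and the case $\mathbf H=0$ is trivial. We work in $Q_{3/4}$. By (2.2), $N<1$ for $r\ge\tau:=C\mathbf H^{1/(n+\kappa)}$, and $N\le C\mathbf H^{1/2}$ for $r\ge\frac14$.

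Let $\tilde u$ be the truncation of $u$ at $\pm4\sqrt\tau$ in $\{r<2\tau\}$, and let $\tilde u=u$ elsewhere. On $\{N<1\}$ we have $|u|\le2\sqrt r$, so $\tilde u=u$ there. In particular the truncation creates no new jump. Let $\tilde\mu$ be the energy measure of $(\tilde u,K)$.

Take a cutoff $\zeta(z)$ equal to $1$ for $|z|\le\frac12$ and supported in $|z|<\frac34$. Put $\eta=\chi\zeta^2$. Apply (2.1) with $X=\eta\,(y,0)$ and $\varphi=\eta\tilde u$, and add the results. Since $\nabla u\cdot\nabla\tilde u=|\nabla\tilde u|^2$, we obtain
$$J+2\int\eta|\nabla_zu|^2+\int_K\eta|\nu_z|^2=\int(2ru_r-\tilde u)\nabla_zu\cdot\nabla_z\eta+\int_K(y\cdot\nu)\,\nu_z\cdot\nabla_z\eta+O(\Lambda),$$
where
$$J=\int\zeta^2(\chi+r\chi')\,d\tilde\mu-\int\zeta^2\chi'(2ru_r-u)u_r-\int_K\zeta^2r\chi'\nu_r^2 .$$

Compare $J$ with $\int\zeta^2\,\mathcal P(\tilde u(\cdot,z),K_z)\,dz$, where $K_z$ is the slice of $K$. On $r\le\frac12$, Fubini and the coarea formula show that $\tilde\mu$ dominates the integrated energy of the slices. On $r\ge\frac12$, the two expressions differ by terms quadratic in $\nabla_zu$ and $\nu_z$, hence by $O(\mathbf H)$. Lemma 3.2 now gives $J\ge-C\mathbf H$.

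By Young's inequality,
$$\mathfrak t(Q_{1/2})\le C(\mathbf H+\Lambda)+C\int_{Q_{3/4}}|2ru_r-\tilde u|^2+C\int_{K\cap Q_{3/4}}|y\cdot\nu|^2 .$$
On $\{N<1\}$ we have $|2ru_r-u|\le Cr^{1/2}N$ and $|y\cdot\nu|\le CrN$. On $\{N=1\}$ we have $|\tilde u|^2\le16\tau$. The last two integrals are therefore at most
$$C\int_{Q_{3/4}}N^2r^2\Big(d\mu+\frac{dx}r\Big)+C\tau\,\big|\{N=1\}\cap Q_{3/4}\big| .$$
The first term is at most $C\mathbf H$ by (2.2). Splitting at $r=\mathbf H^{1/2}$ and using (2.2) again, the volume in the second term is at most $C\mathbf H^{1-\kappa/2}$. Since $1/(n+\kappa)\ge\kappa/2$, the second term is also at most $C\mathbf H$. ∎

## 4. The linearized problem

Suppose that $\epsilon_j\to0$, $\Lambda_j=o(\epsilon_j)$, and $(w_j,g_j)/\epsilon_j\to(w,g)$ in $C^1_{\rm loc}$. Put $t=\log r$ and
$$\Phi=(v,\phi)=\big(w-gU_\theta,\ \tfrac b2r^{1/2}g\big),\qquad\sigma=v|_{\theta=0}+v|_{\theta=2\pi}.$$
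Thus $v$ is the limit of $(u_j-U)/\epsilon_j$, and $f_j/\epsilon_j\to rg$. Linearizing (2.3), and using $b^2/2=1/\pi$, we find
$$v_\theta|_{\theta=0}=\phi_t,\qquad v_\theta|_{\theta=2\pi}=-\phi_t,\tag{4.1}$$
$$L\Phi+r^2\Delta_z\Phi=0,\qquad L\Phi:=\Big(v_{tt}+v_{\theta\theta},\ \phi_{tt}-\tfrac14\phi+\tfrac1\pi\sigma_t\Big).\tag{4.2}$$
As in Lemma 2.2, solutions are smooth for $r>0$ and satisfy scale-invariant interior estimates for every $\mathsf D^k\Phi$.

Set $\langle\Phi,\tilde\Phi\rangle=\int_0^{2\pi}v\tilde v\,d\theta+\pi\phi\tilde\phi$ and
$$\omega(\Phi,\tilde\Phi)=\int_0^{2\pi}(v_t\tilde v-v\tilde v_t)\,d\theta+(\pi\phi_t+\sigma)\tilde\phi-(\pi\tilde\phi_t+\tilde\sigma)\phi .$$
For fields satisfying (4.1), integration by parts in $\theta$ gives
$$\partial_t\omega(\Phi,\tilde\Phi)=\langle L\Phi,\tilde\Phi\rangle-\langle\Phi,L\tilde\Phi\rangle .\tag{4.3}$$

### The planar operator

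The quadratic form of $-L$, with natural boundary conditions (4.1), is
$$\mathcal B(\Phi)=\iint(v_t^2+v_\theta^2)\,d\theta\,dt+\pi\int\big(\phi_t^2+\tfrac14\phi^2\big)dt-2\int\phi\,\sigma_t\,dt .$$

**Lemma 4.1.** *For compactly supported $\Phi$,*
$$\mathcal B(\Phi)\ge c\iint(v_t^2+v_\theta^2)+c\int(\phi_t^2+\phi^2).$$

*Proof.* Take the Fourier transform in $t$. Minimizing over $\hat v$ with $\hat\sigma$ fixed gives
$$\int_0^{2\pi}(\xi^2|\hat v|^2+|\hat v_\theta|^2)\,d\theta\ge\tfrac12\xi\tanh(\pi\xi)|\hat\sigma|^2 .$$
The cross term $2|\xi||\hat\phi||\hat\sigma|$ is therefore at most $k$ times the sum of the two positive terms, where
$$k^2=\frac{2\xi\coth\pi\xi}{\pi(\xi^2+1/4)}\le\frac8{\pi^2}<1 .$$
Here we used $x\coth x\le1+x^2/3$. ∎

The fields $\Phi_\lambda=e^{\lambda t}\big(\cos\lambda(\theta-\pi),\ \sin\pi\lambda\big)$ satisfy (4.1), and
$$L\Phi_\lambda=(0,\mathfrak d(\lambda)e^{\lambda t}),\qquad\mathfrak d(\lambda)=(\lambda^2-\tfrac14)\sin\pi\lambda+\tfrac2\pi\lambda\cos\pi\lambda .$$
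One checks that $\mathfrak d(\pm\frac12)=\mathfrak d'(\pm\frac12)=0$. Insert the partial fraction expansion of the cotangent and apply Taylor's formula in $\lambda^2$ at $\frac14$. This gives
$$\frac{\mathfrak d(\lambda)}{\sin\pi\lambda}=\frac4{\pi^2}\big(\lambda^2-\tfrac14\big)^2\sum_{k\ge1}\frac{k^2}{(k^2-\frac14)^2(\lambda^2-k^2)} .$$
The sum is non-real when $\lambda^2$ is non-real, and negative when $\lambda^2<1$. Also $\mathfrak d(\pm1)\ne0$. So the only zeros of $\mathfrak d$ in $|\operatorname{Re}\lambda|\le1$ are $0$, which is simple, and $\pm\frac12$, which are double.

Adding a constant, translating in $y_1$ or $y_2$, and rotating produce the solutions
$$T_0=(1,0),\quad T_1=-\tfrac b2e^{-t/2}(\cos\tfrac\theta2,0),\quad T_2=-\tfrac b2\Phi_{-1/2},\quad T_3=\tfrac b2\Phi_{1/2}.$$
Four further solutions of $L\Phi=0$ and (4.1) are
$$T_0^*=(t,\tfrac8\pi),\quad T_1^*=e^{t/2}(\cos\tfrac\theta2,0),\quad T_2^*=\partial_\lambda\Phi_\lambda|_{\lambda=1/2},\quad T_3^*=\partial_\lambda\Phi_\lambda|_{\lambda=-1/2}.$$
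Let $\mathcal Z$ be the span of the $T_i$, and let $\mathcal V$ be the span of all eight fields. Parity will refer to $\theta\mapsto2\pi-\theta$, with $\phi$ counted as even.

**Lemma 4.2.** *A field $V\in\mathcal V$ satisfies $\omega(V,T_i)=0$ for all $i$ if and only if $V\in\mathcal Z$.*

*Proof.* By (4.3), $\omega$ is independent of $t$ on $\mathcal V$. So it vanishes on two of the listed fields unless they have the same parity and opposite exponents. Directly,
$$\omega(T_0^*,T_0)=2\pi-16/\pi\ne0,\qquad\omega(T_1^*,T_1)=-\pi b/2\ne0 .$$
Formula (4.3) also gives
$$\omega(\Phi_\lambda,\Phi_{\pm1/2})=\pm\pi\frac{\mathfrak d(\lambda)}{\lambda\pm1/2}\,e^{(\lambda\pm1/2)t},$$
which has a simple zero at $\lambda=\mp\frac12$. Thus $\omega$ vanishes on $\mathcal Z\times\mathcal Z$, and the matrix $\omega(T_i^*,T_k)$ is diagonal and invertible. ∎

The next lemma is an instance of Kondratiev's method [K]. Sobolev norms are taken in the variables $(t,\theta)$.

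**Lemma 4.3.** *Let $\Phi$ be defined for all $t\in\mathbb R$ and satisfy (4.1).*

*(a) If $e^t\Phi\in H^2$ and $e^{|t|}L\Phi\in L^2$, there is $V\in\mathcal V$, depending linearly on $\Phi$, with*
$$|V|+\|e^{-t}(\Phi-V)\|_{H^2}\le C\|e^{|t|}L\Phi\|_{L^2}.$$

*(b) If $L\Phi=0$ and $|\Phi|\le Ce^{\lambda_0t}$ for some $\lambda_0\in(-1,-\frac12)$, then $\Phi=0$.*

*Proof.* The Laplace transform turns $L\Phi=F$ into
$$v''+\lambda^2v=F_1,\qquad v'(0)=-v'(2\pi)=\lambda\phi,\qquad(\lambda^2-\tfrac14)\phi+\tfrac\lambda\pi\sigma=F_2 .$$
Let $v_F$ solve the first equation with zero Neumann data. Then
$$v=v_F+\phi\,\frac{\cos\lambda(\theta-\pi)}{\sin\pi\lambda},\qquad\frac{\mathfrak d(\lambda)}{\sin\pi\lambda}\,\phi=F_2-\frac\lambda\pi\big(v_F(0)+v_F(2\pi)\big).\tag{4.4}$$
The solution operator is meromorphic in $\lambda$, with poles only where the homogeneous problem has a nonzero solution. For odd fields this requires $\cos\pi\lambda=0$, and for even fields $\mathfrak d(\lambda)=0$. So the only poles in $|\operatorname{Re}\lambda|\le1$ are $0$ and $\pm\frac12$.

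In this strip, for large $|\lambda|$, the boundary values of $v_F$ are $O(|\lambda|^{-3/2}\|F_1\|_{L^2})$. Hence (4.4) gives
$$|\lambda|^2|\phi|+\sum_{k\le2}|\lambda|^{2-k}\|\partial_\theta^kv\|_{L^2}\le C\|F\|_{L^2}.$$

For (a), shift the inversion contour from $\operatorname{Re}\lambda=-1$ to $\operatorname{Re}\lambda=1$ and use Plancherel's theorem. It remains to identify the residues, which solve the homogeneous problem. By (4.4), those at $\pm\frac12$ are combinations of the $T_i$ and $T_i^*$ with $i\ge1$. The residue at $0$ has the form $(c_1+c_2t,c_3)$, and the equation forces $c_3=8c_2/\pi$.

For (b), interior estimates show that $e^{-\lambda_0t}\Phi$ is bounded together with its derivatives. Its distributional Fourier transform in $t$ is annihilated by the boundary value problem above. That problem is invertible on the whole line $\operatorname{Re}\lambda=\lambda_0$, so the transform vanishes. ∎

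### Regularity along the axis

Call a solution of (4.1)–(4.2) on $Q_{1/2}$ *balanced* if, for all $\zeta\in C_c^\infty(\{|z|<\frac12\})$ and all $i$,
$$\lim_{t\to-\infty}\int\zeta(z)\,\omega(\Phi,T_i)(t,z)\,dz=0 .$$

**Proposition 4.4.** *Let $\Phi$ be balanced, with $\int_{Q_{1/2}}\langle\Phi,\Phi\rangle\,r\,dr\,dz\le1$. There is a field*
$$Z=c_0T_0+\ell_1(z)T_1+\ell_2(z)T_2+c_3T_3,$$
*with $\ell_1,\ell_2$ affine and all coefficients bounded by $C$, such that for $s\le\frac1{16}$,*
$$|\Phi-Z|+|\mathsf D(\Phi-Z)|\le Cs^{3/2}r^{-1/2}\quad\text{on }Q_s .$$

*Proof.* Mollify $\Phi$ in $z$; the final bounds will not depend on the mollification. By interior estimates, for each $|z|<\frac13$ and each multi-index $k$, the field $e^t\partial_z^k\Phi(\cdot,z)$ is then in $H^2$ on $\{r<\frac14\}$. The balance condition holds pointwise in $z$ for all these derivatives.

Take a cutoff $\eta(t)$ that passes from $1$ to $0$ in $\frac18<r<\frac14$. The field
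$$\tilde\Phi=\big(\eta v+2\eta'\phi\sin\tfrac\theta2,\ \eta\phi\big)$$
satisfies (4.1). For $r<\frac18$ we have $L\tilde\Phi=-e^{2t}\Delta_z\Phi$. Lemma 4.3(a) therefore provides $V(z)\in\mathcal V$ with $e^{-t}(\tilde\Phi-V)\in H^2$. The remainder contributes $O(e^{t/2})$ to $\omega(\Phi,T_i)$. By balance and Lemma 4.2, $V(z)\in\mathcal Z$.

Let $V_-$ be $V$ with its $T_3$ component removed, and put $\Psi=\tilde\Phi-V_-$. By (4.3) and balance, $\int\langle L\tilde\Phi,V_-\rangle\,dt=0$. The field $\Psi$ decays exponentially as $t\to-\infty$, and tends exponentially to a multiple of $T_0$ as $t\to+\infty$. Hence
$$-\int\langle L\tilde\Phi,\tilde\Phi\rangle\,dt=-\int\langle L\Psi,\Psi\rangle\,dt=\mathcal B(\Psi)\ge0 .$$
The last inequality follows from Lemma 4.1 by cutting off over intervals of length tending to infinity.

Write $(\Phi,\Psi)_*=\int_0^{1/8}\langle\Phi,\Psi\rangle\,r\,dr$. Interior estimates bound the contribution of the cutoff region, so we have shown that $-(\Delta_z\Phi,\Phi)_*\le C$. Multiply by a cutoff $\zeta(z)^2$ and integrate:
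$$\int\zeta^2\|\nabla_z\Phi\|_*^2\,dz\le C+4\int|\nabla\zeta|^2\|\Phi\|_*^2\,dz .$$
The same argument applies to each $\partial_z^k\Phi$. Induction and Sobolev embedding give $\sup_{|z|\le1/4}\|\partial_z^k\Phi\|_*\le C_k$.

Lemma 4.3(a) now bounds every derivative of $V(z)$, and gives $|\Phi-V(z)|\le Cr$ on $Q_{1/8}$. These bounds survive removal of the mollification.

Define $Z$ by Taylor expansion of $V$ at $z=0$, to first order for $T_1,T_2$ and to order zero for $T_0,T_3$. On $Q_{2s}$,
$$|\Phi-Z|\le C(s^2r^{-1/2}+s)\le Cs^{3/2}r^{-1/2}.$$
Since $Z$ solves (4.1)–(4.2), interior estimates give the derivative bound. ∎

## 5. Non-concentration at the axis

Fix $\gamma=1+\kappa/4$.

**Proposition 5.1.** *There are $r_0,C>0$ such that every $\Lambda$-minimizer in $Q_2$ satisfies*
$$\sup_{0<r\le1}r^\gamma a(r,0)\le C\Big[\sup_{r_0\le r\le1}a(r,0)+\sup_{0<r\le1}r^\gamma\big(r^{1-n}\mathfrak t(Q_r)\big)^{1/2}+\Lambda\Big].$$

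*Proof.* Suppose that the inequality fails for $(u_j,K_j)$ with $r_0=1/j$ and $C=j$. Let $M_j\in(0,1]$ be the left side. Choose $r_j$ with $r_j^\gamma a_j(r_j,0)\ge M_j/2$. Then $r_j<1/j$ for $j>2$.

Put $\epsilon_j=a_j(r_j,0)\le1$ and rescale by $r_j$. For each fixed $R>0$ and large $j$, the new pairs satisfy
$$a_j(1,0)=\epsilon_j,\qquad a_j(R,0)\le2\epsilon_jR^{-\gamma},\qquad\mathfrak t_j(Q_R)=o(\epsilon_j^2),\qquad\Lambda_j=o(\epsilon_j).\tag{5.1}$$

*The nonlinear limit.* By (K2) and Lemma 2.1, a subsequence converges to a cylinder over a planar global minimizer. By (5.1) and Lemma 2.2, $(w_j,g_j)$ converges in $C^1$ near each circle $(R,0)$ with $R$ large. So the planar limit is graphical for large $r$, with $N\le2r^{-\gamma}$. By (K4b), it is a crack tip up to an isometry and a constant.

Since $\gamma>1$, the bound $N\le2r^{-\gamma}$ excludes any rotation, change of sign, additive constant or translation. Indeed, these would make $N$ of order $1$, $1$, $r^{-1/2}$ and $r^{-1}$ respectively. The limit is therefore $(U,P)$. By (K3), $N_j\to0$ locally uniformly in $\{r>0\}$. In particular $\epsilon_j\to0$.

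*The linear limit.* On compact sets of circles, the squared $L^2$ norm of $\nabla_z(w_j,g_j)$ is controlled by $\mathfrak t_j$, so it is $o(\epsilon_j^2)$. By (5.1) and Poincaré's inequality in $z$, the sequence $(w_j,g_j)/\epsilon_j$ is bounded in $L^2_{\rm loc}$. By Lemma 2.2, a subsequence converges in $C^1_{\rm loc}$.

The resulting field $\Phi$ is independent of $z$, solves $L\Phi=0$, and satisfies $|\Phi|\le Cr^{1/2-\gamma}$. It is nonzero because $a_j(1,0)=\epsilon_j$. This contradicts Lemma 4.3(b). ∎

We need an integrated form of this estimate. Fix $s\le\frac12$ and let $M(z)=\sup_{r\le s}r^\gamma a(r,z)$. Apply Proposition 5.1 at scale $s$ about each point $(0,z)$ with $|z|<s$. Square the result and bound the supremum of the tilt terms by a dyadic sum.

For $r\le s$, the integral over $|z|<s$ of $\mathfrak t((0,z)+Q_r)$ is at most $Cr^{n-2}\mathfrak t(Q_{2s})$. The dyadic sum of $r^{2\gamma-1}$ converges, so this bounds $\int M^2dz$. Finally, $a^2r^{1+\kappa}\le M^2r^{-1+\kappa/2}$. We conclude that, for $\varrho<s$,
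$$\int_{Q_s\cap\{r<\varrho\}}a^2r^{1+\kappa}\,dr\,dz\le C_s\,\varrho^{\kappa/2}\Big[\sup_{r_0s\le r\le s,\ |z|<s}a^2+\mathfrak t(Q_{2s})+\Lambda^2\Big].\tag{5.2}$$

## 6. Excess decay and $C^{1,\alpha}$ regularity

**Proposition 6.1.** *Given $\alpha\in(0,\frac12)$, there are $s,\varepsilon_1,C>0$ with the following property. If a $\Lambda$-minimizer in $Q_2$ has $\epsilon^2:=\mathbf H+\Lambda\le\varepsilon_1$, then after a change of frame of size at most $C\epsilon$,*
$$\mathbf H(s)+s\Lambda\le s^{2\alpha}\epsilon^2 .$$
*This remains true if the new origin is moved along the new axis by at most $s$.*

*Proof.* We choose $s<\frac1{50}$ at the end. Suppose that the statement fails along a sequence with $0<\epsilon_j\to0$.

By (2.2) and Lemma 2.2, a subsequence of $(w_j,g_j)/\epsilon_j$ converges in $C^1_{\rm loc}$ on $Q_{3/4}\cap\{r>0\}$. The limit gives a solution $\Phi$ of (4.1)–(4.2) with $\int\langle\Phi,\Phi\rangle\,r\,dr\,dz\le C$. By Proposition 3.1, $\mathfrak t_j(Q_{1/2})\le C\epsilon_j^2$.

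*Step 1: $\Phi$ is balanced.* For a graphical planar pair, the force, torque and flux across the circle of radius $r$ are
$$\mathcal F=-\frac1r\int_g^{g+2\pi}e^{i\theta}(u_t+iu_\theta)^2d\theta+e^{ig}\frac{1+ig_t}{\sqrt{1+g_t^2}},$$
$$\mathcal M=-2\int_g^{g+2\pi}u_tu_\theta\,d\theta+\frac{rg_t}{\sqrt{1+g_t^2}},\qquad\mathcal I=\int_g^{g+2\pi}u_t\,d\theta .$$
All three vanish for the crack tip. Using $U_t+iU_\theta=\frac b2r^{1/2}e^{-i\theta/2}$, $2/b=\pi b$ and one integration by parts, we compute their linearizations:
$$\begin{aligned}\dot{\mathcal F}&=-br^{-1/2}\int e^{i\theta/2}(v_t+iv_\theta)\,d\theta+i(g+g_t)=2\omega(\Phi,T_1)+2i\,\omega(\Phi,T_2),\\ \dot{\mathcal M}&=br^{1/2}\int\big(v_t\sin\tfrac\theta2-v_\theta\cos\tfrac\theta2\big)d\theta+rg_t=2\omega(\Phi,T_3),\\ \dot{\mathcal I}&=\int v_t\,d\theta-2\phi=\omega(\Phi,T_0).\end{aligned}$$

Apply (2.1) to $(u_j,K_j)$ with $\varphi=\eta(r)\zeta(z)$ and $X=\varphi Y$, where $Y$ is $e_1$, $e_2$ or $(-y_2,y_1,0)$. Note that $\mathsf S:DY=0$. Let $\eta$ tend to the indicator of $[0,\varrho]$.

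The terms containing $\eta'$ become, up to sign, integrals of $\zeta$ against $\operatorname{Re}\mathcal F$, $\operatorname{Im}\mathcal F$, $\mathcal M$ and $\mathcal I$ of the slices at $r=\varrho$. The errors are $O_\varrho(\epsilon_j^2)$.

Each term containing $\nabla\zeta$ has a factor $\nabla_zu_j$ or $\nu_z$. By Cauchy–Schwarz and (K1), it is at most
$$C_\zeta\,\mu_j(Q_{1/2}\cap\{r<\varrho\})^{1/2}\,\mathfrak t_j(Q_{1/2})^{1/2}\le C_\zeta\,\varrho^{1/2}\epsilon_j .$$
Divide by $\epsilon_j$ and let $j\to\infty$. This gives $|\int\zeta\,\omega(\Phi,T_i)\,dz|\le C_\zeta\varrho^{1/2}$ at $r=\varrho$. So $\Phi$ is balanced.

*Step 2: change of frame.* Take $Z$ from Proposition 4.4. It is the variation of the model produced by adding the constant $c_0$ and by the infinitesimal isometry
$$(y,z)\mapsto\big(\ell(z)+c_3(-y_2,y_1),\ -(D\ell)^Ty\big).$$
Move the frame by $\epsilon_j$ times this symmetry. In the new frames the linear limit is $\Phi-Z$. By (K1) we still have $\mathfrak t_j(Q_{1/4})\le C\epsilon_j^2$.

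By (5.2) at scale $2s$, the region $r<\varrho$ contributes at most $C_s\varrho^{\kappa/2}$ to $\epsilon_j^{-2}\mathbf H_j(2s)$. On $r\ge\varrho$ we have $C^1$ convergence. Let $j\to\infty$ and then $\varrho\to0$. Proposition 4.4 gives
$$\limsup_j\epsilon_j^{-2}\mathbf H_j(2s)\le Cs^{-n-\kappa}\int_{Q_{2s}}\frac{s^3}{r^2}\,r^{1+\kappa}\,dr\,dz\le C_0s,$$
with $C_0$ independent of $s$.

After moving the origin along the axis by at most $s$, the excess at scale $s$ is at most $2^{n+\kappa}\mathbf H_j(2s)$. Choosing $s$ with $(2^{n+\kappa}C_0+1)s<s^{2\alpha}$ gives a contradiction. ∎

### Proof of Theorem 1, parts 1 and 2

*Reduction.* Pairs satisfying the hypothesis with $\varepsilon_0=j^{-2}$, rescaled by $1/j$, have singular sets converging to $P$. By (2.4), after a fixed rescaling and an adjustment of sign and constant, we may therefore assume that the pair is defined in $Q_2$ and that $\epsilon^2=\mathbf H+\Lambda$ is as small as we wish.

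*Limit frames.* Fix $|z_0|\le\frac12$. Iterate Proposition 6.1, starting at $(0,z_0)$ and at scale $\frac12$. At the scales $s_k=s^k/2$ we obtain frames in which the excess is at most $C\epsilon^2s_k^{2\alpha}$. Consecutive origins, bases and constants differ by at most
$$C\epsilon s_k^{1+\alpha},\qquad C\epsilon s_k^\alpha,\qquad C\epsilon s_k^{1/2+\alpha}$$
respectively.

All the axes make an angle $O(\epsilon)$ with the original one. So at each step we can slide the origin along the new axis, by $O(\epsilon s_k^{1+\alpha})$, to keep its original $z$-coordinate equal to $z_0$.

The frames converge to a frame $F(z_0)$ with origin $\xi(z_0)=(h(z_0),z_0)$, basis $e_i(z_0)$ and constant $c(z_0)$. Apply (2.2) at each scale and pass to this frame. It follows that the rescalings at $\xi(z_0)$ converge to the model, and that
$$N\le C\epsilon r^\alpha\quad\text{on }\{|z|<r<\tfrac14\},\text{ in the frame }F(z_0).\tag{6.1}$$
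By Lemma 2.2, the scale-invariant $C^{1,1/2}$ norms obey the same bound in a slightly smaller region.

In the original coordinates, the punctured disc $\{z=z_0,\ 0<|y-h(z_0)|<\frac15\}$ lies inside that region. Hence $K$ meets this disc in exactly one arc, which issues from $\xi(z_0)$ and has slope $O(\epsilon)$.

*Comparison of frames.* Let $|z|,|z'|<10^{-3}$ and $\delta=|\xi(z)-\xi(z')|$. Choose $x\in K$ in the slice through $\xi(z)$, at distance $10\delta$ from $\xi(z)$. Then (6.1) applies at $x$ in both frames. In either frame, at $x$,
$$\nu=e_2+O(\epsilon\delta^\alpha),\qquad\nabla u^+=\tfrac b2r^{-1/2}\big(e_1+O(\epsilon\delta^\alpha)\big),$$
$$y=(r,0)+O(\epsilon\delta^{1+\alpha}),\qquad u^+=c+br^{1/2}+O(\epsilon\delta^{1/2+\alpha}).$$
The formula for $\nabla u^+$ shows that the two values of $r$ differ by $O(\epsilon\delta^{1+\alpha})$. Comparing the four formulas then gives, for $i=1,2$,
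$$\begin{gathered}|e_i(z)-e_i(z')|\le C\epsilon\delta^\alpha,\qquad|c(z)-c(z')|\le C\epsilon\delta^{1/2+\alpha},\\ |(\xi(z)-\xi(z'))\cdot e_i(z)|\le C\epsilon\delta^{1+\alpha}.\end{gathered}\tag{6.2}$$
Therefore $\delta\le2|z-z'|$ and $h\in C^{1,\alpha}$. The normal space of $\Gamma=\{y=h(z)\}$ is spanned by $e_1(z)$ and $e_2(z)$.

*Conclusion.* The description of the slices shows that $K$ is a graph over $\{y_1\ge h_1(z)\}$ near the origin. Let $x,x'\in K\setminus\Gamma$. If $|x-x'|\le\frac1{10}\operatorname{dist}(x,\Gamma)$, the $C^{1,1/2}$ bound gives
$$|\nu(x)-\nu(x')|\le C\epsilon|x-x'|^\alpha.$$
Otherwise the same bound follows from (6.1) and (6.2), by comparing the two normals with $e_2(z)$ and $e_2(z')$. This proves part 1.

For part 2, apply (6.1) at the point of $\Gamma$ nearest to $x$, and use $|\nabla U|^2=1/(2\pi r)$. ∎

## 7. Smoothness of the front

We now prove part 3 of Theorem 1. Let $\Lambda=0$. After zooming in at a point of $\Gamma$, we may assume that the description of §6 holds in a neighbourhood of $\overline{Q_2}$, with $\epsilon$ as small as we wish. By Lemma 2.2, (6.1) holds for derivatives of every order.

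### Step 1: coordinates adapted to the front

We choose $p(r,z)\in\mathbb R^2$ and a new angle $g(r,z)$ so that the map
$$\Theta(r,\theta,z)=\big(p+re^{i(\theta+g)},\,z\big)$$
sends $\{\theta=0\}$ into $K$, and so that $w=u\circ\Theta-U$ satisfies
$$\int_0^{2\pi}w\cos\tfrac\theta2\,d\theta=\int_0^{2\pi}w\cos\theta\,d\theta=0 .\tag{7.1}$$
For each $(r,z)$ these are three equations for $(p-h(z))/r$ and $g$. At the model, the first equation linearizes to $\dot p_2/r+\dot g=0$, and
$$\dot w=\tfrac b2r^{1/2}\big[(\dot p_1/r)\cos\tfrac\theta2+(\dot p_2/r-\dot g)\sin\tfrac\theta2\big].$$
Since $\int\sin\frac\theta2\cos\theta\,d\theta\ne0$, the linearized system is invertible. The implicit function theorem and (6.1) give a unique small solution. The equations do not involve $h$, so $p$ and $g$ are smooth for $r>0$.

Write
$$\mathbf w=(p,g,w),\qquad\Xi=\mathcal D\mathbf w:=\big(\nabla_{r,z}p,\ g,\ \mathsf Dg,\ r^{-1/2}\mathsf Dw\big).$$
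For the exact model in the frame $F(z)$, this construction yields a field $\Xi^z(\theta)$ that depends only on $\theta$, by dilation and translation invariance. It depends smoothly on $e_1(z)$ and $e_2(z)$. Hence (6.1) gives
$$|\Xi(r,\theta,z)-\Xi^z(\theta)|+r|\nabla_z\Xi|\le C\epsilon r^\alpha .$$
Together with (6.2), this shows that
$$\sup_{r,\theta}\|\Xi(r,\theta,\cdot)\|_{C^{0,\alpha}}\le C\epsilon .\tag{7.2}$$
In particular $|D\Theta-I|\le C\epsilon$. So $\Theta$ is bi-Lipschitz, maps $P$ onto $K$ locally, and $p(0,z)=h(z)$.

In these coordinates the energy is $\int W(\theta,\mathcal D\mathbf w)\,dr\,d\theta\,dz$, with $W$ smooth for $\mathcal D\mathbf w$ near $0$. From now on, integrals and norms use the measure $dr\,d\theta\,dz$ unless another is indicated.

Call $\dot{\mathbf w}$ a *test field* if it satisfies (7.1), vanishes for large $r$, and has $\mathcal D\dot{\mathbf w}$ bounded and square integrable. It need not vanish at $r=0$. Test fields supported in $Q_1$ generate bi-Lipschitz competitors. Both our pair and the model are minimizers, the latter by (K4a) and slicing. So for these fields
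$$\int A(\Xi)\cdot\mathcal D\dot{\mathbf w}=0,\qquad A(\Xi):=W'(\theta,\Xi)-W'(\theta,0).\tag{7.3}$$

### Step 2: coercivity

We claim that every test field satisfies
$$\int W''(\theta,0)[\mathcal D\dot{\mathbf w},\mathcal D\dot{\mathbf w}]\ge c\|\mathcal D\dot{\mathbf w}\|_2^2 .\tag{7.4}$$
The associated variation is $\Phi=(v,\phi)=(\dot w,0)+\dot p_1T_1+\dot p_2T_2+\dot gT_3$. By (7.1), the components of $m=(r^{-1/2}\dot p,\ r^{1/2}\dot g)$ are fixed linear combinations of
$$\phi,\qquad\int v\cos\tfrac\theta2\,d\theta,\qquad\int v\cos\theta\,d\theta .\tag{7.5}$$

Split the energy into the integrated energy of the slices and the remainder $\int|\nabla_zu|^2dx+\int_K(1-|\nu_y|)\,d\mathcal H^{n-1}$. The quadratic part of the remainder is $\int\langle\nabla_z\Phi,\nabla_z\Phi\rangle\,r\,dr\,dz$. By (7.5), it controls all the $z$-derivatives in $\mathcal D\dot{\mathbf w}$.

Now fix a slice, and suppose first that $\dot{\mathbf w}$ is compactly supported in $0<r<\infty$. The crack tip is a critical point, so the quadratic part of the planar energy is the form of the linearized equations, namely $\mathcal B(\Phi)$. Both weights in (7.5) have mean zero. Lemma 4.1 and Poincaré's inequality in $\theta$ thus give
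$$\mathcal B(\Phi)\ge c\int(|m|^2+|m_t|^2)\,dt+c\iint(\dot w_t^2+\dot w_\theta^2)\,d\theta\,dt .$$
This controls the remaining components of $\mathcal D\dot{\mathbf w}$ in $L^2(dr\,d\theta)$.

For a general test field, subtract the constants $\dot p(0)$ and $\dot w(0)$ on the slice. This does not change those components. Then cut off near $r=0$ and, logarithmically, near $r=\infty$. The cutoff errors tend to zero in $L^2(dr\,d\theta)$. This proves (7.4).

### Step 3: gaining derivatives in $z$

Let $\Delta_j$ be the Littlewood–Paley projections in $z$, and let $\mathcal X^k=L^2_{r,\theta}H^k_z$. We use the following consequence of Bony's paralinearization theorem and the standard commutator estimates [BCD, Ch. 2]. If $f\in H^k\cap C^{0,\alpha}$ with $k>0$, $A$ is smooth with $A(0)=0$, and $\eta\in C_c^\infty$, then
$$\|A(f)\|_{H^k}\le C\|f\|_{H^k},\qquad\big\|\Delta_j(\eta A(f))-A'(f)\Delta_j(\eta f)\big\|_{L^2}\le C2^{-j(k+\alpha)}\|f\|_{H^k}.\tag{7.6}$$
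Here $C$ depends on $f$ only through $\|f\|_{C^{0,\alpha}}$.

By (7.2), $\Xi\in\mathcal X^{\alpha/2}_{\rm loc}$, where "local" includes neighbourhoods of $r=0$. Suppose that $\Xi\in\mathcal X^k_{\rm loc}$ for some real $k>0$.

Let $\eta(r,z)$ be a cutoff supported in $Q_1$. Let $\tilde\Xi$ be $\Xi$ times a second cutoff equal to $1$ on the support of $\eta$. With $\mathbf w^\flat=(p,rg,r^{1/2}w)$, we have
$$\mathcal D(\eta\mathbf w)=\eta\,\mathcal D\mathbf w+\nabla\eta\otimes\mathbf w^\flat,\qquad|\nabla_z\mathbf w^\flat|\le|\mathcal D\mathbf w| .$$
Put $Y_j=\mathcal D\Delta_j(\eta\mathbf w)$. Since $\mathcal D$ commutes with $\Delta_j$, for $j\ge1$ we get
$$\|Y_j-\Delta_j(\eta\Xi)\|_2\le C2^{-j(k+1)},\qquad\|\Delta_j(\eta\mathbf w^\flat)\|_2\le C2^{-j}\|Y_j\|_2 .$$
Testing (7.3) with $\eta\Delta_j^2(\eta\mathbf w)$ therefore gives
$$\Big|\int\Delta_j(\eta A(\Xi))\cdot Y_j\Big|\le C2^{-j(k+1)}\|Y_j\|_2 .$$
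Apply (7.6) for each $(r,\theta)$. The constants are uniform by (7.2), and we obtain
$$\int W''(\theta,\tilde\Xi)[Y_j,Y_j]\le C2^{-j(k+\alpha)}\|Y_j\|_2 .$$
Since $|\tilde\Xi|\le C\epsilon$, (7.4) bounds the left side below by $\frac c2\|Y_j\|_2^2$. The smallness of $\epsilon$ needed here does not depend on $k$. Hence $\|Y_j\|_2\le C2^{-j(k+\alpha)}$, and so $\Xi\in\mathcal X^{k+\alpha/2}_{\rm loc}$.

By induction, all $z$-derivatives of $p$ and $\partial_rp$ are locally square integrable up to $r=0$. The trace $h=p(0,\cdot)$ is therefore $C^\infty$. This completes the proof of Theorem 1. ∎

## 8. Proofs of Theorems 2 and 3

*Proof of Theorem 2.* By (2.4), the pairs rescaled by $R_j$ have excess $\epsilon_j^2\to0$, after adjusting signs and constants. So the conclusions of §6 hold in balls of radius $cR_j$.

The front $\Gamma$ is the set near which $\nabla u$ is unbounded. The data $e_1,e_2,c$ at each of its points are determined by the blow-up. Thus, along a subsequence with fixed sign, these objects do not depend on $j$ when expressed in the original variables.

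In those variables, (6.1) and (6.2) hold with $\epsilon$ replaced by $\epsilon_jR_j^{-\alpha}$. Let $j\to\infty$. Then (6.2) shows that $\Gamma$ is affine and that $e_1,e_2,c$ are constant along it. Finally, (6.1) gives $N\equiv0$ in this frame. ∎

For Theorem 3 we use Lemenant's theorem [L1]. It states that if $n=3$, $\Lambda s$ is small, and $K$ is sufficiently close in $B_s(x)$, relative to $s$, to a plane or a cone $Y$ centred at $x\in K$, then $K$ is a $C^1$-diffeomorphic image of that cone near $x$. Together with Theorem 1, this gives the following statement.

$(*)$ *Suppose in (K2) that $n=3$, that $0\in K_j$, and that the limit set is a plane, a half-plane or a copy of $Y$. Then $0$ is an ordinary point of $K_j$ for large $j$.*

Indeed, in a small ball about $0$ the limit set coincides with one of these three cones centred at $0$.

*Proof of Theorem 3(1).* If the statement fails, there are minimizers in $B_1$ for which $0\in K_j$ is not ordinary and $\mathfrak t_j(B_1)+\Lambda_j\to0$. Rescale by $s_j\to0$, chosen so that $s_j^{-2}\mathfrak t_j(B_1)\to0$.

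By Lemma 2.1, a subsequence converges to a cylinder over a planar global minimizer with nonempty singular set. That set is a line, three half-lines meeting at $120^\circ$, or a half-line. This follows from [DL] if its complement is disconnected, and from [Dea] otherwise. This contradicts $(*)$. ∎

*Proof of Theorem 3(2).* Suppose that there are uncountably many non-ordinary points at which $(K-x)/s$ converges. We may assume that they lie in a compact subset of $\Omega$. Each limit is a cone.

Fix a metric for local Hausdorff convergence. It makes the family of closed sets containing $0$ compact. By the pigeonhole principle, for each $j$ there are a cone $\mathcal K_j$, a scale $s_j<1/j$, and uncountably many of these points $x$ such that $(K-x)/s$ is within $1/j$ of $\mathcal K_j$ for all $s\le s_j$.

Choose two such points $x_j\ne x_j'$ with $d_j=|x_j-x_j'|\le s_j$. Along a subsequence, $(K-x_j)/d_j$ and $(K-x_j')/d_j$ converge to the same cone, and $(x_j'-x_j)/d_j\to e$. This cone is invariant under translation by $\pm e$, hence under all translations along $\mathbb Re$.

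By Lemma 2.1 and (K4b), the cone is a plane, a half-plane or a copy of $Y$. By $(*)$, $x_j$ is ordinary for large $j$, a contradiction. ∎
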